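\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\ov}{\overline}
\newcommand{\e}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A Sharp Growth Condition for\\ Localization in Uniform Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a uniform algebra with maximal ideal space $X$. We prove that $A=C(X)$ if, near each point, a separating family of real-valued functions can be approximated to within $\e$ by elements of $A$ of norm at most $\exp\exp(o(1/\e))$. Nothing is assumed about the structure of $X$ or the generators of $A$, and the result is false with $O(1/\e)$ in place of $o(1/\e)$. This determines the threshold in the localization problem of the 1965 Tulane symposium. We also prove that every approximately regular uniform algebra is local, answering a question of Anderson and Izzo.
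\end{abstract}

\section{Introduction}

Throughout, $X$ is a compact Hausdorff space and $\|\cdot\|_E$ is the supremum norm over a set $E$. A uniform algebra on $X$ is a closed, unital, point-separating subalgebra $A$ of $C(X)$. It is \emph{natural} if its maximal ideal space $\mathfrak M_A$ is $X$.

It follows from work of Rainwater \cite{R} that $A=C(X)$ whenever every continuous function agrees near each point with an element of $A$. The localization problem \cite[p.~348]{B} asks whether, for natural $A$, it is enough that every continuous function be a uniform limit of elements of $A$ near each point. The answer is affirmative for the algebras $R(K)$ of rational approximation in the plane, by Bishop's localization theorem \cite[II.10]{G}. Izzo \cite{I1} obtained an affirmative answer for algebras generated by $C^1$ functions on two-manifolds. Anderson and Izzo \cite{AI} did so for algebras generated by real-analytic functions on suitable compact subsets of real-analytic varieties.

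Those results depend on the differentiable structure. We make no structural assumption, and ask instead how large the local approximants may be on the rest of $X$.

\begin{definition}
For a compact set $N\subset X$, a function $f\in C(N)$, and $\e>0$, put
\[ M(f,N;\e)=\inf\{\|g\|_X: g\in A,\ \|f-g\|_N\le\e\}, \]
with $\inf\emptyset=\infty$. We call $f$ \emph{tame on $N$} if
\[ \lim_{\e\to0}\ \e\,\log^+\log^+M(f,N;\e)=0 . \]
\end{definition}

Our main result is the following characterization of $C(X)$.

\begin{theorem}\label{main}
Let $A$ be a natural uniform algebra on $X$. Suppose that each point of $X$ has a compact neighborhood $N$ whose points are separated by the real-valued functions that are tame on $N$. Then $A=C(X)$.
\end{theorem}

If tameness is replaced by mere finiteness of $M(f,N;\e)$, the hypothesis says that $A|_N$ is dense in $C(N)$. For metrizable $X$, the Baire category theorem shows that this is exactly the hypothesis of the localization problem. Naturality cannot be omitted, as the disc algebra on the circle shows.

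For polynomial approximation we obtain criteria that refer only to small pieces of the set. As usual, $P(X)$ is the closure of the polynomials in $C(X)$.

\begin{corollary}\label{poly}
Let $X\subset\C^n$ be compact and polynomially convex. Suppose that each point of $X$ is the center of an open ball $B$ for which one of the following holds.
\begin{enumerate}
\item Each $\bar z_i$ can be approximated to within $\e$ on $X\cap B$ by holomorphic functions on $B$ that are bounded there by $\exp\exp(o(1/\e))$.
\item The set $X\cap\ov B$ is not pluripolar, and on this set the distance from each $\bar z_i$ to the polynomials of degree at most $d$ is $o(1/\log d)$.
\end{enumerate}
Then $P(X)=C(X)$.
\end{corollary}

The doubly exponential bound in Theorem~\ref{main} is best possible.

\begin{theorem}\label{sharp}
There are a compact metrizable space $X$, a natural uniform algebra $A\ne C(X)$ on $X$, compact sets $X_1,X_{-1}$ whose interiors cover $X$, and a sequence of real-valued continuous functions $u_j$ separating the points of $X$, such that for certain constants $C_j$,
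\[ M(u_j,X_{\pm1};\e)\le\exp\exp(C_j/\e)\qquad(0<\e<1). \]
\end{theorem}

Thus the localization problem has an affirmative answer below the order of growth $\exp\exp(1/\e)$, and a negative one at that order. The example has infinitely many generators. We do not prove that the rates in Corollary~\ref{poly} are optimal.

Our last result concerns exact, rather than approximate, local membership. Call a set $\mathcal E\subset C(X)$ \emph{local} if it contains every continuous function that agrees near each point of $X$ with an element of $\mathcal E$. Kallin \cite{K} discovered that a natural uniform algebra need not be local; see also \cite{I2}. A natural algebra $A$ is \emph{approximately regular} if for every closed set $E\subset X$ and every $p\in X\setminus E$ there is an $f\in A$ with $|f(p)|>\|f\|_E$. Wilken \cite{W} proved that such an algebra has the locality property for covers by two open sets. For later partial results see \cite{Ko}. Anderson and Izzo \cite[Section~1]{AI} record the case of arbitrary covers as open, and they single out two instances: algebras for which every point is a peak point, and algebras with the \emph{countable approximation property}. The latter means that for each $f\in C(X)$, the space $X$ is a countable union of compact sets on each of which $f$ is a uniform limit of elements of $A$.

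\begin{theorem}\label{local}
A natural uniform algebra $A$ on $X$ is approximately regular if and only if every closed $A$-submodule of $C(X)$ is local. In particular, every approximately regular uniform algebra is local.
\end{theorem}

A natural algebra for which every point is a peak point is clearly approximately regular. So is a natural algebra on a metrizable space with the countable approximation property \cite[Lemma~2.4]{AI}. Both kinds of algebra are therefore local.

Section~\ref{prelims} explains the role of the double exponential and collects some lemmas. The three theorems are proved in Sections~\ref{sec3}, \ref{sec4} and~\ref{sec5}, which are independent of one another.

\section{Preliminaries}\label{prelims}

We begin with the idea behind Theorem~\ref{main}. Suppose $g\in A$ is within $\e$ of a real function on an open set $U$. Then $g(U)$ lies in a thin strip, on which $\exp(-e^{-\zeta/2\e})$ is bounded and acts as a cutoff function with error $\exp(-e^{c/\e})$. We would like to correct this error by solving a $\db$-problem near the joint spectrum of finitely many elements of $A$, in the manner of H\"ormander and Wermer \cite{HW}. Naturality provides a pseudoconvex neighborhood on which to work, but gives no information about its size. We therefore use naturality to produce only one neighborhood and build the others recursively. The approximants of accuracy $\e$ supply plurisubharmonic functions strong enough to confine those of accuracy $\e/2$. The argument is in the spirit of Levinson's $\log\log$ theorem \cite{L}, although that theorem is not used.

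A finite tuple $a$ of elements of $A$ is regarded as a map from $X$ to some $\C^\nu$. A tuple \emph{extends} $a$ if it is obtained by appending further elements of $A$. A subset of the larger Euclidean space \emph{lies over} $O\subset\C^\nu$ if its projection is contained in $O$. We write $\widehat E$ for the polynomial hull of $E$. A closed set $K\subset X$ is \emph{$A$-convex} if the maximal ideal space of $\ov{A|_K}$ is $K$. A natural algebra is approximately regular precisely when all closed sets are $A$-convex \cite[II.6]{G}. The following is the Arens--Calder\'on lemma.

\begin{lemma}\label{AC}
Let $K$ be $A$-convex, let $a$ be a tuple, and let $O$ be an open set containing $a(K)$. There is a tuple $b$ extending $a$ such that $\widehat{b(K)}$ lies over $O$. The same is then true of every extension of $b$.
\end{lemma}

\begin{proof}
If $\lambda\notin a(K)$, there are $e_i\in A$ with $\|1-\sum(a_i-\lambda_i)e_i\|_K\le1/2$. The corresponding polynomial inequality persists on the hull of $(a,e)(K)$, so the projection of that hull is a compact set that omits $\lambda$. Finitely many of the complements of these compact sets cover $\widehat{a(K)}\setminus O$. Append all the corresponding $e_i$, and note that the projection of a hull is contained in the hull of the projection.
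\end{proof}

We use the Oka--Weil theorem, the solvability of the first Cousin problem on pseudoconvex open sets, and the fact that pseudoconvexity is a local property of the boundary \cite{H2}. A polynomially convex compact set has a basis of bounded pseudoconvex neighborhoods. We also need two further standard results.
\begin{enumerate}
\item[(F)] If $A$ is natural and $G$ is holomorphic near $a(X)$, then $G\circ a\in A$ \cite[Chapter~III]{G}.
\item[(H)] If $D\subset\C^\nu$ is a bounded pseudoconvex open set and $\alpha$ is a $\db$-closed $(0,1)$-form in $L^2(D)$, then $\db v=\alpha$ has a solution with $\|v\|_{L^2}\le\sqrt e\,(\operatorname{diam}D)\|\alpha\|_{L^2}$ \cite[Theorem~2.2.3]{H1}.
\end{enumerate}
It is important that the constant in (H) does not depend on $\nu$.

\begin{lemma}\label{algebra}
The functions that are tame on $N$ form an algebra containing $A|_N$.
\end{lemma}

\begin{proof}
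Approximants of accuracy $\e$ and norm at most $M$ for two functions give approximants of accuracy $C\e$ and norm at most $2M+M^2$ for their sum and product. Such changes do not affect tameness.
\end{proof}

Finally, we record a three circles inequality for nearly holomorphic functions.

\begin{lemma}\label{three}
Let $h$ be $C^1$ near a closed annulus $R$ in the closed unit disc. Suppose that $|h|\le1$ and $|\partial h/\partial\bar\lambda|\le\eta/2$ on $R$, and that $|h|\le\eta$ on one boundary circle. Then $|h|\le3\eta^\theta$ at every point where the harmonic measure of that circle is at least $\theta$.
\end{lemma}

\begin{proof}
We may assume $\eta\le1$. The Cauchy transform of $\partial h/\partial\bar\lambda$ over $R$ is bounded by $\eta$. Subtracting it from $h$ leaves a holomorphic function bounded by $2$ on $R$ and by $2\eta$ on the circle. Hadamard's theorem bounds this function by $2\eta^\theta$ at the points in question.
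\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{poly}}\label{sec3}

We first deduce the corollary. Here $P(X)$ is natural, and by Lemma~\ref{algebra} it suffices to show that each $\bar z_i$ is tame on a neighborhood of each point.

In case (1), let $N$ be the part of $X$ in the concentric closed ball of half the radius. An approximant bounded by $M\ge2$ on $B$ is within $\e$ on $N$ of its Taylor polynomial of degree $d=\lceil\log_2(M/\e)\rceil$. That polynomial is bounded on $X$ by $MC^d\le (M/\e)^{C'}$, so $\bar z_i$ is tame on $N$. In case (2), take $N=X\cap\ov B$. Accuracy $\e$ is attained with a degree $d=\exp(o(1/\e))$. Since $N$ is not pluripolar, the Bernstein--Walsh inequality \cite[Chapter~5]{Kl} gives $\|p\|_X\le C^d\|p\|_N$ for polynomials $p$ of degree at most $d$. Again $\bar z_i$ is tame on $N$.

We turn to Theorem~\ref{main}. Let $N$ be as in the hypothesis. By Lemma~\ref{algebra} and the Stone--Weierstrass theorem, the real tame functions are dense among the real continuous functions on $N$. In particular, $A|_N$ is dense in $C(N)$.

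Passing to a star refinement, choose a cover of $X$ by nonempty open sets $W_1,\dots,W_m$ with the following property. If $I_j=\{i:W_i\cap W_j\ne\emptyset\}$, then $\bigcup_{i\in I_j}\ov W_i$ lies in the interior $U_j$ of a neighborhood $N_j$ as in the hypothesis. Choose closed sets $F_j\subset W_j$ that cover $X$, and real functions $u_j$, tame on $N_j$, with
\[ u_j>5\ \text{ on }F_j,\qquad u_j<-1\ \text{ on }N_j\setminus W_j . \]
Define $v_j\in C(X)$ to be $(u_j-3)^+$ on $W_j$ and $0$ elsewhere.

It suffices to prove that every $v_j$ belongs to $A$. Indeed, $v=\sum v_j$ is then a positive element of $A$, hence invertible. For $f\in C(X)$ we have $fv_j\in A$, because $f$ is approximable on $N_j$. Thus $f=v^{-1}\sum fv_j\in A$.

Put $\e_k=2^{-k}$. Choose $g_{j,k}\in A$ and a nondecreasing sequence $M_k\ge3$ such that
\[ \|g_{j,k}-u_j\|_{N_j}\le\e_k,\qquad\|g_{j,k}\|_X\le M_k,\qquad\e_k\log\log M_k\to0 . \]
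Set $L_k=\log(M_{k+1}/\e_k)$ and $T_k=\frac12e^{1/(2\e_k)}$. Then
\begin{equation}\label{growth}
kL_k/T_k\to0 .
\end{equation}
Fix $k_0\ge7$ such that $L_k\le T_k$ for all $k\ge k_0$.

\begin{lemma}\label{start}
There are a tuple $a$ whose first $m$ entries are the $g_{j,k_0}$, a bounded pseudoconvex open set $D$ with coordinates $\zeta_1,\zeta_2,\dots$, open sets $V_1,\dots,V_m\subset D$, and a number $0<r\le\e_{k_0}/2$, such that the following hold.
\begin{enumerate}
\item[(a)] $V_j$ is a relatively open and closed subset of $D\cap\{\Re\zeta_j>0\}$, and $|\Im\zeta_j|<2\e_{k_0}$ on $V_j$.
\item[(b)] Each point of $V_j$ lies in $V_i\cap\{\Re\zeta_i>4\}$ for some $i\in I_j$.
\item[(c)] For each $x\in X$, the polydisc $P(x)$ with center $a(x)$ and radius $r$ lies in $D$. It is disjoint from $V_j$ if $x\notin W_j$. If $x\in W_j$ and $u_j(x)\ge1$, then $a(x)\in V_j$.
\end{enumerate}
\end{lemma}

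\begin{proof}
By compactness, $(g_{1,k_0},\dots,g_{m,k_0})$ extends to a tuple $b$ for which $b(\ov W_j)$ and $b(X\setminus U_j)$ are disjoint for every $j$. Let $O_j$ be an open neighborhood of $b(\ov W_j)$ whose closure misses $b(X\setminus U_j)$, and put $E_j=\ov O_j\cap\{\Re\zeta_j\ge0\}$. If $b(x)\in E_j$, then $x\in U_j$ and $u_j(x)>-1$, so $x\in W_j$. Such an $x$ also lies in $F_i$ for some $i\in I_j$. It follows that $b(X)$ misses the closed sets
\[ E_j\setminus O_j,\qquad E_j\cap\{|\Im\zeta_j|\ge2\e_{k_0}\},\qquad E_j\setminus\bigcup_{i\in I_j}\bigl(O_i\cap\{\Re\zeta_i>4\}\bigr). \]
By Lemma~\ref{AC} there are an extension $a$ of $b$ and a bounded pseudoconvex neighborhood $D$ of $a(X)$ that lies over the complement of all these sets. Let $V_j$ be the part of $D$ over $O_j\cap\{\Re\zeta_j>0\}$. Then (a) and (b) hold. The compact set $b(X\setminus W_j)$ misses $E_j$, so (c) holds for small $r$.
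\end{proof}

For $k\ge k_0$, let $a_k$ be obtained from $a$ by appending the functions $g_{j,l}$ with $1\le j\le m$ and $k_0<l\le k$. Write $\zeta_{j,l}$ for the corresponding coordinates, and $\zeta_{j,k_0}=\zeta_j$. Let $P_k(x)$ be the product of $P(x)$ with the discs $|\zeta_{j,l}-g_{j,l}(x)|<\e_l/2$, $k_0<l\le k$. In any set lying over $D$, we continue to write $V_j$ for the part over $V_j$.

We shall use the entire function
\[ H_k(\zeta)=\exp\bigl((3-\zeta)/(2\e_k)\bigr). \]
On the strip $|\Im\zeta|<2\e_k$ we have $|\arg H_k|<1$, so $\Re H_k\ge|H_k|/2$. Hence, on that strip,
\begin{equation}\label{Hk}
\Re H_k\ge T_k\ \text{ if }\Re\zeta\le2,\qquad 0<\Re H_k\le1\ \text{ if }\Re\zeta\ge3 .
\end{equation}
The next lemma is the heart of the proof.

\begin{lemma}\label{domains}
For each $k\ge k_0$ there is a bounded pseudoconvex open set $D_k$, lying over $D$, such that for all $j$:
\begin{enumerate}
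\item[(i)] $P_k(x)\subset D_k$ for every $x\in X$;
\item[(ii)] for $k_0\le l<k$, the quantity $|\zeta_{j,l+1}-\zeta_{j,l}|$ is less than $4M_{l+1}$ on $D_k$, and less than $11\e_l$ on $V_j$;
\item[(iii)] $|\Im\zeta_{j,k}|<2\e_k$ on $V_j\cap\{\Re\zeta_{j,k}\ge1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $D_{k_0}=D$, and suppose that $D_k$ has been constructed. Since $22\e_{k_0}<1/4$, condition (ii) gives
\begin{equation}\label{drift}
|\zeta_{j,k}-\zeta_j|<1/4\quad\text{on }V_j .
\end{equation}
Put $S_{j,k}=V_j\cap\{\Re\zeta_{j,k}>1\}$. A limit point of $S_{j,k}$ in $D_k$ has $\Re\zeta_j\ge3/4$, so it lies in $V_j$ by (a). Therefore
\begin{equation}\label{bdry}
\Re\zeta_{j,k}=1\quad\text{on }D_k\cap\partial S_{j,k}.
\end{equation}

Define $\sigma_i=\min\{L_k,\Re H_k(\zeta_{i,k})\}$ on $S_{i,k}$, and $\sigma_i=L_k$ on the rest of $D_k$. By (iii), \eqref{Hk} and \eqref{bdry}, we have $\sigma_i=L_k$ near $D_k\cap\partial S_{i,k}$. Hence $-\sigma_i$ is continuous and plurisubharmonic on $D_k$. So is $-\psi_j$, where
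\[ \psi_j=\min_{i\in I_j}\sigma_i . \]
We have $0<\psi_j\le L_k$ everywhere. By (b), \eqref{drift} and \eqref{Hk}, we have $\psi_j\le1$ on $V_j$. The set
\[ D'=\bigl\{|\zeta_{j,k+1}-\zeta_{j,k}|<4\e_ke^{\psi_j}\text{ for all }j\bigr\}\subset D_k\times\C^m \]
is therefore bounded and pseudoconvex. It satisfies (ii) with $k+1$ in place of $k$, because $\e_ke^{L_k}=M_{k+1}$ and $4e<11$. In particular \eqref{drift} holds on $D'$ with $k+1$ in place of $k$.

Obtain $D_{k+1}$ by removing from $D'$ the sets
\[ Z_j=V_j\cap\{\Re\zeta_{j,k+1}\ge1,\ |\Im\zeta_{j,k+1}|\ge2\e_{k+1}\}. \]
Then (ii) and (iii) hold. To see that $D'\setminus Z_j$ is open and pseudoconvex, consider any ball $B$ of radius $1/4$. If $\Re\zeta_j<3/4$ throughout $B$, then $B$ misses $Z_j$. Otherwise $\Re\zeta_j>0$ throughout $B$, and by (a) the set $V_j\cap B$ is a union of components of $D'\cap B$. Removing $Z_j$ amounts to intersecting those components with a set of the form $\{\zeta_{j,k+1}\in\Pi\}$, with $\Pi\subset\C$ open. This preserves pseudoconvexity. Thus $D_{k+1}$ is locally pseudoconvex, and hence pseudoconvex.

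It remains to verify (i). Consider a point of $P_{k+1}(x)$, and fix $j$. If $x\in U_j$, then
\[ |\zeta_{j,k+1}-\zeta_{j,k}|\le\tfrac32\e_k+\tfrac34\e_k<4\e_k,\qquad|\Im\zeta_{j,k+1}|<2\e_{k+1}. \]
If $x\notin U_j$, then by (c) the point lies over none of the $V_i$ with $i\in I_j$. It is then outside $Z_j$, and it satisfies $\psi_j=L_k$ and
\[ |\zeta_{j,k+1}-\zeta_{j,k}|\le2M_{k+1}+\e_k<4\e_ke^{L_k}. \]
In both cases the conditions with index $j$ are met.
\end{proof}

We can now show that $v_j\in A$. Fix $j$. Constants $C$ will be independent of $k$ and $x$. By (ii),
\begin{equation}\label{volume}
(\operatorname{diam}D_k)\bigl(\operatorname{vol}D_k/\operatorname{vol}P_k(x)\bigr)^{1/2}\le Ce^{CkL_k}.
\end{equation}
Let $\chi$ be a smooth function with $0\le\chi\le1$, equal to $0$ on $(-\infty,4/3]$ and to $1$ on $[5/3,\infty)$. Put $\phi_k(\zeta)=(\zeta-3)\exp(-H_k(\zeta))$, and define
\[ \Phi_k=\chi(\Re\zeta_{j,k})\,\phi_k(\zeta_{j,k})\ \text{ on }S_{j,k},\qquad\Phi_k=0\ \text{ on }D_k\setminus S_{j,k}. \]
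By \eqref{bdry}, $\Phi_k$ is smooth. By (iii), \eqref{Hk} and \eqref{drift}, we have $|\db\Phi_k|\le Ce^{-T_k}$ everywhere, and $|\Phi_k|\le Ce^{-T_k}$ where $\Re\zeta_{j,k}\le2$. Use (H) to solve $\db w_k=\db\Phi_k$ on $D_k$, and put $G_k=\Phi_k-w_k$. Then $G_k$ is holomorphic, and $G_k\circ a_k\in A$ by (F).

The value $G_k(a_k(x))$ is the mean of $\Phi_k-w_k$ over $P_k(x)$. By (H) and \eqref{volume}, the mean of $w_k$ has modulus at most $C\exp(CkL_k-T_k)$. If $\Phi_k$ is holomorphic on $P_k(x)$, its mean is $\Phi_k(a_k(x))$. If it is not, then $P_k(x)$ meets $\{\Re\zeta_{j,k}\le5/3\}$, and so $|\Phi_k|\le Ce^{-T_k}$ on all of $P_k(x)$. In either case, \eqref{growth} gives
\[ \|G_k\circ a_k-\Phi_k\circ a_k\|_X\le C\exp(CkL_k-T_k)\to0 . \]

Finally, $\phi_k(\zeta)-(\Re\zeta-3)^+\to0$ uniformly for $\Re\zeta$ bounded and $|\Im\zeta|<2\e_k$. This is clear where $|\Re\zeta-3|\ge\delta$, and where $|\Re\zeta-3|<\delta$ both terms are $O(\delta+\e_k)$. By (c), $\Phi_k(a_k(x))$ vanishes if $x\notin W_j$, and it equals $\phi_k(g_{j,k}(x))$ if $x\in W_j$ and $u_j(x)\ge2$. At the remaining points $v_j(x)=0$ and $|\Phi_k(a_k(x))|\le|\phi_k(g_{j,k}(x))|$. Hence $\Phi_k\circ a_k\to v_j$ uniformly. So $v_j\in A$, and Theorem~\ref{main} is proved.

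\section{Proof of Theorem~\ref{sharp}}\label{sec4}

We adjoin to $R(K)$, for a suitable Swiss cheese $K$, new generators that approximate the conjugates of the earlier ones on a half-plane. The holes of $K$ are numerous enough to confine Jensen measures, but too small to obstruct the propagation of smallness. Swiss cheeses combining these two features were constructed, for another purpose, by Feinstein \cite{F}.

Let $Q\ge100$ be a large number, to be fixed later. In this section $C$ denotes absolute constants, independent of $Q$. For $n\ge0$ put
\[ \e_n=Q^{-n},\qquad M_n=\exp\exp(Q/\e_n),\qquad N_n=e^{2/\e_n},\qquad r_n=e^{-N_n}. \]
For $n\ge1$ we have $\log M_{n-1}=e^{1/\e_n}$ and $N_n=(\log M_{n-1})^2$.

Write $z=x+iy$. For $n\ge1$, put $c_n=(-1)^n(\frac12+\e_n)$ and $q_n(z)=1+e^{N_n(z-c_n)}$. The zeros $c_n+(2l+1)\pi i/N_n$ of $q_n$ will be called the \emph{centers of row $n$}. Let $K_n$ be the square $|x|,|y|\le4$ with the open discs of radius $r_k$ about the centers of row $k$ removed, for $1\le k\le n$. Put $K=\bigcap K_n$.

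Write each $n\ge1$ as $2^m(2l+1)$, and put $m(n)=m$ and $s_n=(-1)^l$. Note that $m(n)<n$. On the space of complex sequences $(g_0,g_1,\dots)$, set $z=g_0$ and
\[ \varphi_n=\bar g_{m(n)}/M_{m(n)},\qquad w_n=g_n-\varphi_n\qquad(n\ge1). \]
Let $Y_n$ consist of the sequences with $z\in K_n$ such that, for all $i\ge1$,
\[ |w_i|\le2\e_iM_i\ \text{ if }s_ix\ge3/4,\qquad|w_i|\le2\e_i\ \text{ otherwise.} \]
By induction $|g_i|\le M_i$ on $Y_n$. Hence $Y_n$ and $Y=\bigcap Y_n$ are compact.

Let $A$ be the uniform algebra on $Y$ generated by the $g_i$ and the rational functions of $z$ with poles off $K$. Let $X=\mathfrak M_A$, and regard $A$ as a natural algebra on $X$. Then $z(X)\subset K$ and the $g_i$ separate the points of $X$, so $X$ is metrizable. For $s=\pm1$, let $X_s$ be the part of $X$ where $sx\le1/2$.

\begin{lemma}\label{jensen}
For every $n\ge1$, $|w_n|\le2\e_n$ on $X_{s_n}$.
\end{lemma}

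\begin{proof}
Let $p\in X$, and let $\mu$ be a Jensen measure for $p$ on $Y$ \cite[II.2]{G}. Each $q_k(z)$ is invertible in $A$, so $\int\log|q_k|\,d\mu=\log|q_k(p)|$. The functions $N_k^{-1}\log|q_k|$ are uniformly bounded on $K$, since $|q_k|\ge r_k$ there. For fixed $x$ we have $N_k|x-c_k|\to\infty$. Hence these functions tend pointwise to $(x-\frac12)^+$ along even $k$, and to $(x+\frac12)^+$ along odd $k$. Since also $\int x\,d\mu=x(p)$, bounded convergence gives
\[ \int(sx-\tfrac12)^+\,d\mu=(sx(p)-\tfrac12)^+\qquad(s=\pm1). \]
If $p\in X_{s_n}$, it follows that $\mu$ is supported in $Y\cap X_{s_n}$, where $|w_n|\le2\e_n$. Now use $w_n(p)=\int w_n\,d\mu$.
\end{proof}

Fix $m$ and $s$. For those $n$ with $m(n)=m$ and $s_n=s$, the function $M_mg_n$ has norm at most $M_mM_n$ and is within $2M_m\e_n$ of $\bar g_m$ on $X_s$. These $n$ form an arithmetic progression. Therefore the functions $\Re g_m$ and $\Im g_m$ satisfy the estimate in Theorem~\ref{sharp}. It remains to prove that $\bar z\notin A$, which we do by eliminating the variables one at a time.

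For $n\ge1$ and $0<t\le\e_n$, put $t_i=\e_i+\dots+\e_{n-1}+t$ for $1\le i\le n$, so that $t_n=t$ and $t_i<2\e_i$. Let $G_n(t)$ be the square $|x|,|y|<3+t_1$ with the closed discs of radius $(2-t_1)r_k$ about the centers of row $k$ removed, for $1\le k\le n$. Put $\Lambda_i=M_i$ if $s_ix>1-t_1$, and $\Lambda_i=1$ otherwise. Define open sets
\[ \Omega_n(t)=\{(g_0,\dots,g_n):z\in G_n(t),\ |w_i|<t_i\Lambda_i\text{ for }1\le i\le n\}. \]
They increase with $t$. Write $G_n=G_n(\e_n)$ and $\Omega_n=\Omega_n(\e_n)$, and let $\Omega_0$ be the square $|x|,|y|<3$. Each point of $\Omega_n$ extends to a point of $Y_n$, by setting $w_i=0$ for $i>n$.

Put $|\db F|=\sum_i|\partial F/\partial\bar g_i|$. Call $F\in C^1(\Omega_n)$ \emph{admissible} if $|F-\bar z|\le1$ and $|\db F|\le1/M_n$. The next lemma says that an admissible function hardly depends on its last variable.

\begin{lemma}\label{propagate}
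The following holds if $Q$ is large enough. Let $n\ge1$, let $F$ be admissible on $\Omega_n$, and let $(p,g_n)\in\Omega_n(\e_n/2)$ satisfy $|w_n|<\e_n/2$. Then $|F(p,g_n)-F(p,\varphi_n(p))|\le r_n$.
\end{lemma}

\begin{proof}
Write $\e=\e_n$, $\sigma=M_n^{-1/2}$ and $\kappa=1/100$. Fix $\tau$ with $|\tau|<\e/2$. On $\Omega^*=\Omega_n\cap\{|w_n|<\e/2\}$, define
\[ h(p,g_n)=\tfrac12\bigl(F(p,g_n+\tau)-F(p,g_n)\bigr). \]
Then $|h|\le1$ and $|\db h|\le1/M_n$. We must show that $|h|\le r_n/2$ at the points of $\Omega_n(\e/2)$ where $w_n=0$.

For $d\ge0$, say that $h$ has \emph{order $d$} on a set if $|h|\le9\sigma^{\exp(-d)}$ there. Consider a closed annulus in $\Omega^*$, lying in a complex line, whose radius in each coordinate is at most $M_{n-1}$. Since $M_{n-1}/M_n\le\sigma$, Lemma~\ref{three} gives the following rule.
\begin{enumerate}
\item[(R1)] If $h$ has order $d$ on one boundary circle, then it has order $d+\log(1/\theta)$ wherever the harmonic measure of that circle is at least $\theta$. Here $0<\theta\le1/2$.
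\end{enumerate}
Let $P$ be a closed polydisc in a fiber $z=\text{const}$, and let $jP$ denote its dilate about its center. Suppose $4P\subset\Omega^*$ and the radii of $4P$ are at most $M_{n-1}$. Applying (R1) on the lines through the center gives a second rule.
\begin{enumerate}
\item[(R2)] If $h$ has order $d$ on $P$, then it has order $d+1$ on $2P$.
\end{enumerate}

Let $\gamma(z)\in\C^n$ be the value of $(g_1,\dots,g_n)$ for which all $w_i$ vanish. Each component of $\gamma$ is $1$-Lipschitz. Let $B(z)$ be the closed polydisc with center $\gamma(z)$ and radius $\kappa\e$. For $z\in G_n$ we have $\{z\}\times4B(z)\subset\Omega^*$. Say that \emph{$z$ has order $d$} if $h$ has order $d$ on $\{z\}\times B(z)$. If $|z-z'|\le\kappa\e$, then $B(z')\subset2B(z)$. Thus (R2), followed by (R1) in the variable $z$ with the other variables fixed, gives a third rule.
\begin{enumerate}
\item[(R3)] Let $R\subset G_n$ be a closed annulus of diameter at most $\kappa\e$. If all points of one boundary circle have order $d$, then a point of $R$ at which that circle has harmonic measure at least $\theta$ has order $d+1+\log(1/\theta)$. Again $0<\theta\le1/2$.
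\end{enumerate}

\emph{Step 1. Every $z$ with $|z-2s_n|\le1/4$ has order $0$.} Here $\Lambda_n=M_n$. So about each point of $\{z\}\times B(z)$, the set $\Omega_n$ contains a closed disc of radius $M_n^{1/2}$ in the last variable. On this disc, $F-\bar z$ is within $2\sigma$ of a holomorphic function bounded by $2$, as one sees by subtracting a Cauchy transform. The Schwarz lemma then gives $|h|\le4\sigma$ at the center.

\emph{Step 2. Every point of $G_n(\e/2)$ has order $C/\e$.} Put $\omega(z)=\min\{\e,\operatorname{dist}(z,\partial G_n)\}$, and let $\Delta(z)$ be the closed disc with center $z$ and radius $\kappa\omega(z)/8$. By (R3), if all points of $\Delta(z)$ have order $d$, then all points of $2\Delta(z)$ have order $d+2$. Since $\omega$ is $1$-Lipschitz, $2\Delta(z)$ contains $\Delta(z')$ whenever $|z'-z|\le\kappa\omega(z)/16$. By Step~1, a point joined to $2s_n$ by a path $\Gamma$ in $G_n$ therefore has order $C(1+\int_\Gamma|dz|/\omega)$.

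First let $z_1\in G_n(3\e/4)$ have distance at least $1/N_n$ from all centers of rows $k\le n$. The strips $S_k=\{|x-c_k|<\e_k/2\}$ are disjoint, and the holes of row $k$ have distance at least $\e_k/4$ from the complement of $S_k$. Form $\Gamma$ as follows. If $z_1$ lies in a strip $S_k$ with $k\le n$, move horizontally, away from the line $x=c_k$, to the edge of that strip. Then move vertically to the real axis, and along it to $2s_n$. If $\delta_k$ denotes the distance to the holes of row $k$ in $G_n$, then
\[ \int_\Gamma\frac{|dz|}\omega\le\frac C\e+\sum_{k\le n}\int_{\Gamma\cap S_k}\frac{|dz|}{\delta_k}. \]
On the real axis, $\delta_k\ge\frac12\max\{1/N_k,|x-c_k|\}$. The real axis thus contributes at most $C\sum_{k\le n}\log N_k\le C/\e$ to the sum.

Along the initial horizontal segment, the distance $\rho$ to the nearest center of row $k$ increases. Hence $\delta_k\ge\e r_k/4$ and $\rho\ge\max\{1/N_n,|x-c_k|\}$ there. The part where $\rho\le4r_k$ has length at most $4r_k$, so it contributes at most $16/\e$. On the rest, $\delta_k\ge\rho/2$, and the contribution is at most $C\log N_n\le C/\e$. So $z_1$ has order $C/\e$.

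Now let $z_1\in G_n(\e/2)$ satisfy $|z_1-a|<1/N_n$ for a center $a$ of a row $k\le n$. Let $\rho_0$ be the radius of the hole about $a$ in $G_n(3\e/4)$. Then $\rho_0\ge r_n$ and $|z_1-a|\ge(1+\e/8)\rho_0$. The annulus $\rho_0\le|z-a|\le1/N_n$ lies in $G_n$, and its outer circle consists of points of the kind just treated. The harmonic measure of that circle at $z_1$ is at least $\e/(16N_n)$. By (R3), $z_1$ has order $C/\e$.

\emph{Step 3. The function $h$ has order $C/\e$ at every point $(z,g^*)\in\Omega_n(\e/2)$ with $w_n=0$.} We work in the fiber over $z$. For $i<n$, let $\Lambda_i$ and $t_i$ be as in the definition of $\Omega_n$, and now put $\Lambda_n=1$. Let $P\subset\C^n$ be the closed polydisc about the origin with radii $\kappa\e\Lambda_i$.

On the segment from $\gamma(z)$ to $g^*$ we have $|w_i|\le(t_i-\e/2)\Lambda_i$ for $i<n$, and $w_n=0$, because the $w_i$ are real-affine. Adding a vector in $4P$ changes $w_i$ by at most $8\kappa\e\Lambda_i$. So $g+4P$ lies in the fiber of $\Omega^*$ for every $g$ on the segment.

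The polydisc $B(z)$ contains $\gamma(z)+P/M_{n-1}$. By Step~2 and (R1), applied on the lines through $\gamma(z)$ with $\theta=1/\log M_{n-1}=e^{-1/\e}$, the function $h$ has order $C/\e$ on $\gamma(z)+P$. Moreover $|g_i^*-\gamma_i(z)|\le|w_i|+2\le3\Lambda_i$. Hence at most $C/\e$ applications of (R2) along the segment bring us to $g^*$.

Let $C_0$ be the absolute constant obtained in Step~3. At the points in question,
\[ |h|\le9\exp\bigl(-\tfrac12e^{(Q-C_0)/\e}\bigr). \]
This is at most $r_n/2=\frac12\exp(-e^{2/\e})$ as soon as $Q\ge C_0+3$.
\end{proof}

\begin{lemma}\label{descend}
The following holds if $Q$ is large enough. If $n\ge1$ and $F$ is admissible on $\Omega_n$ with $|F-\bar z|\le\alpha\le1/2$, then there is an admissible function $F'$ on $\Omega_{n-1}$ with $|F'-\bar z|\le\alpha+\e_n$.
\end{lemma}

\begin{proof}
Put $\delta=1/M_{n-1}$. Let $\beta$ be a smooth radial probability density on $\C$, supported in the disc of radius $\delta$, with $\beta\le C\delta^{-2}$ and $|\nabla\beta|\le C\delta^{-3}$. Let $\chi:\C\to[0,1]$ be smooth, with $|\nabla\chi|\le C/r_n$, equal to $0$ within $3r_n$ of the centers of row $n$, and equal to $1$ at distance at least $4r_n$ from them. In the square $|x|,|y|\le4$, both the area of $\{\chi\ne1\}$ and the integral of $|\nabla\chi|$ are at most $CN_nr_n$.

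For $p=(z,g_1,\dots,g_{n-1})\in\Omega_{n-1}$, integrate with respect to area in $\zeta$ and $\xi$ to define
\[ F'(p)=\iint\chi(\zeta)\,F(\zeta,g_1,\dots,g_{n-1},\xi)\,\beta(z-\zeta)\,\beta(\varphi_n(p)-\xi). \]
We have $4\delta<\e_nr_{n-1}$. Consequently the points $(\zeta,g_1,\dots,g_{n-1},\xi)$ that contribute to the integral lie in $\Omega_n(\e_n/2)$ and satisfy $|w_n|<\e_n/2$. Since $\beta$ is radial, convolution with it reproduces $\bar z$. Hence
\[ |F'-\bar z|\le\alpha+C\delta^{-2}N_nr_n . \]

Now differentiate, transferring the derivative of $\beta(z-\zeta)$ to $\chi F$ by integration by parts. The terms in which $F$ is differentiated contribute at most $1/M_n$ to $|\db F'|$. The term in which $\chi$ is differentiated contributes at most $C\delta^{-2}N_nr_n$. In the remaining term, $\beta(\varphi_n(p)-\xi)$ is differentiated. Since $\int\nabla\beta=0$, we may subtract from $F$ any quantity independent of $\xi$, so Lemma~\ref{propagate} bounds this term by $C\delta^{-1}r_n$. Thus
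\[ |\db F'|\le M_n^{-1}+CM_{n-1}^2N_nr_n . \]
Recall that $N_n=(\log M_{n-1})^2$ and $r_n=M_{n-1}^{-\log M_{n-1}}$. For large $Q$, the right-hand side is at most $1/M_{n-1}$, which is at most $\e_n$. Both assertions follow.
\end{proof}

Fix $Q$ as in these lemmas, and suppose that $\bar z\in A$. Then there is a polynomial $F$ in finitely many $g_i$, with coefficients rational in $z$ and without poles on $K$, such that $|F-\bar z|<1/4$ on $Y$. By compactness, for all large $n$ the coefficients have no poles on $K_n$ and the same inequality holds on $Y_n$. For large $n$, then, $F$ is holomorphic and admissible on $\Omega_n$.

Applying Lemma~\ref{descend} $n$ times gives a function $F_0$ on $\Omega_0$ with $|F_0-\bar z|\le1/2$ and $|\db F_0|\le1/M_0$. By Green's formula,
\[ 2\pi=\Bigl|\int_{|z|=1}\bar z\,dz\Bigr|\le\pi+\Bigl|\int_{|z|=1}F_0\,dz\Bigr|\le\pi+\frac{2\pi}{M_0}. \]
This contradiction proves Theorem~\ref{sharp}.

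\section{Proof of Theorem~\ref{local}}\label{sec5}

We treat bounded linear functionals on $A$ as analytic functionals. Say that a closed set $K\subset X$ \emph{carries} $\ell\in A^*$ if the following holds for every tuple $a$ and every neighborhood $W$ of $\widehat{a(K)}$: the numbers $\ell(p\circ a)$ are bounded as $p$ ranges over the polynomials with $|p|\le1$ on $W$. Integration against a measure on $K$ is carried by $K$. Only the zero functional is carried by the empty set, since in that case $W$ may be taken to be empty.

The next lemma adapts Martineau's argument on intersections of carriers \cite{M} to algebras that need not be finitely generated.

\begin{lemma}\label{intersect}
Suppose that $K_1$, $K_2$ and $K_1\cup K_2$ are $A$-convex. If $K_1$ and $K_2$ both carry $\ell$, then so does $K_1\cap K_2$.
\end{lemma}

\begin{proof}
Let $a$ be a tuple, and let $W$ be an open set containing $a(K_1\cap K_2)$. The compact sets $K_j\setminus a^{-1}(W)$ are disjoint, so they have disjoint images under some extension $b$ of $a$. Then $b(K_1)\cap b(K_2)$ lies over $W$. Choose open sets $O_j\supset b(K_j)$ such that $O_1\cap O_2$ lies over $W$.

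By three applications of Lemma~\ref{AC}, there is an extension $c$ of $b$ such that $\widehat{c(K_j)}$ lies over $O_j$ for $j=1,2$, and the hull $E$ of $c(K_1\cup K_2)$ lies over $O_1\cup O_2$. Let $D$ be a pseudoconvex neighborhood of $E$ that lies over $O_1\cup O_2$. Let $D_j$ be its part over $O_j$. Choose a polynomially convex compact neighborhood $E'\subset D$ of $E$, and compact neighborhoods $E_j\subset E'\cap D_j$ of $\widehat{c(K_j)}$.

The Cousin problem is solvable on $D$. By the open mapping theorem, there is therefore a constant $C$ such that every holomorphic function bounded by $1$ on $D_1\cap D_2$ can be written as $f_1-f_2$, with $f_j$ holomorphic on $D_j$ and $|f_j|\le C$ on $E_j$.

Apply this to a polynomial $p$ in the original variables with $|p|\le1$ on $W$. The function equal to $f_1$ on $D_1$ and to $p+f_2$ on $D_2$ is holomorphic on $D$. By the Oka--Weil theorem, it is within $1$ of a polynomial $q$ on $E'$. Then $|q|\le C+1$ on $E_1$, and $|p-q|\le C+1$ on $E_2$. Since $K_1$ and $K_2$ carry $\ell$, both terms on the right in
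\[ \ell(p\circ a)=\ell(q\circ c)+\ell\bigl((p-q)\circ c\bigr) \]
are bounded independently of $p$.
\end{proof}

Suppose that $A$ is approximately regular, so that Lemma~\ref{intersect} applies to any two closed sets. Let $\mathcal E$ be a closed $A$-submodule of $C(X)$. Suppose that $f\in C(X)$ agrees with $f_j\in\mathcal E$ on $U_j$, where the open sets $U_1,\dots,U_m$ cover $X$. Given a measure $\mu$ annihilating $\mathcal E$, define $\ell(g)=\int gf\,d\mu$ for $g\in A$. Since $gf_j\in\mathcal E$,
\[ \ell(g)=\int_{X\setminus U_j}g\,(f-f_j)\,d\mu . \]
So each set $X\setminus U_j$ carries $\ell$. By Lemma~\ref{intersect}, so does their intersection, which is empty. Hence $\int f\,d\mu=\ell(1)=0$, and $f\in\mathcal E$ by the Hahn--Banach theorem.

Conversely, suppose that all closed submodules are local. Let $E$ be closed and $p\notin E$. Let $\mathcal E$ be the closed submodule of continuous functions that are uniform limits of elements of $A$ on $E\cup\{p\}$. It contains the constants and all continuous functions vanishing on $E\cup\{p\}$. Choose $f\in C(X)$ with $f=0$ on $E$ and $f(p)=1$. Near any point other than $p$, the function $f$ agrees with a function vanishing on $E\cup\{p\}$. Near $p$, the same is true of $f-1$. Hence $f\in\mathcal E$, and some $g\in A$ satisfies $|g(p)|>\|g\|_E$. Thus $A$ is approximately regular, and Theorem~\ref{local} is proved.

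\begin{thebibliography}{99}
\bibitem{AI} J. T. Anderson and A. J. Izzo, \emph{Localization for uniform algebras generated by real-analytic functions}, Proc. Amer. Math. Soc. 145 (2017), 4919--4930. Numbering follows arXiv:1509.08041.
\bibitem{B} F. T. Birtel (ed.), \emph{Function Algebras} (Tulane University, 1965), Scott, Foresman, 1966.
\bibitem{F} J. F. Feinstein, \emph{Trivial Jensen measures without regularity}, Studia Math. 148 (2001), 67--74.
\bibitem{G} T. W. Gamelin, \emph{Uniform Algebras}, Prentice-Hall, 1969.
\bibitem{H1} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965), 89--152.
\bibitem{H2} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{HW} L. H\"ormander and J. Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. 23 (1968), 5--21.
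\bibitem{I1} A. J. Izzo, \emph{Localization for uniform algebras generated by smooth functions on two-manifolds}, Bull. London Math. Soc. 42 (2010), 652--660.
\bibitem{I2} A. J. Izzo, \emph{Nonlocal uniform algebras on three-manifolds}, Pacific J. Math. 259 (2012), 109--116.
\bibitem{K} E. Kallin, \emph{A nonlocal function algebra}, Proc. Nat. Acad. Sci. U.S.A. 49 (1963), 821--824.
\bibitem{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.
\bibitem{Ko} W. Kotz\'e, \emph{Approximately normal function algebras which are local}, Comment. Math. Univ. Carolin. 21 (1980), 193--199.
\bibitem{L} N. Levinson, \emph{Gap and Density Theorems}, Amer. Math. Soc., 1940.
\bibitem{M} A. Martineau, \emph{Sur les fonctionnelles analytiques et la transformation de Fourier--Borel}, J. Analyse Math. 11 (1963), 1--164.
\bibitem{R} J. Rainwater, \emph{A remark on regular Banach algebras}, Proc. Amer. Math. Soc. 18 (1967), 255--256.
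\bibitem{W} D. R. Wilken, \emph{Approximate normality and function algebras on the interval and the circle}, in \cite{B}, 98--111.
\end{thebibliography}
\end{document}
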